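\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\p}{\partial}
\newcommand{\wt}{\widetilde}
\title{Symplectic Embeddings of Anosov Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

A Riemannian metric $g$ on a closed manifold $M$ determines a compact
symplectic manifold: the bundle $D_g\subset T^*M$ of covectors of length at
most one, with the differential of the Liouville form $\lambda$. When does one
of these embed symplectically in another?

We solve this problem for surfaces when the first metric has Anosov geodesic
flow, for instance when it is negatively curved. Throughout, $M$ is a closed
connected oriented surface of genus at least two, $\gamma$ ranges over the
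nontrivial free homotopy classes of loops, and $L_g(\gamma)$ is the least
length of a loop in $\gamma$.

\begin{theorem}\label{riem}
Let $g_0$ be a smooth Riemannian metric on $M$ with Anosov geodesic flow, and
let $g$ be any smooth Riemannian metric on $M$. Then $D_{g_0}$ embeds
symplectically in the interior of $D_g$ if and only if
\[
\sup_\gamma \frac{L_{g_0}(\gamma)}{L_{f^*g}(\gamma)}<1
\]
for some diffeomorphism $f$ of $M$. If this holds with $f$ the identity, a
Hamiltonian diffeomorphism of $T^*M$ moves $D_{g_0}$ into the interior of
$D_g$.
\end{theorem}

It is well known that lengths obstruct embeddings, see \cite{SZ,FZ}, and we
deduce the ``only if'' part from published results later in this
introduction. The new statement is that nothing else obstructs them.

The evident source of embeddings is the cotangent lift of a diffeomorphism
which shortens all tangent vectors. This cannot prove Theorem \ref{riem}.
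A.~Gogolev and J.~Marshall Reber \cite{GMR} perturb any negatively curved
surface so that all closed geodesics become longer, although no such
diffeomorphism exists. What was known to follow from an inequality between
marked length spectra is an inequality between areas. This is due to C.~Croke
and N.~Dairbekov \cite{CD} in negative curvature, and surfaces with Anosov
geodesic flow were treated recently by M.~Cossarini and S.~Sabourau \cite{CS}.
Since the volume of $D_g$ is a fixed multiple of the area of $g$, Theorem
\ref{riem} realizes the area inequality by embeddings.

\medskip\noindent{\bf Remark}
Some hypothesis on $g_0$ is necessary. Attaching a large bubble inside a small
disk makes the area as large as we like, while the numbers $L_{g_0}(\gamma)$
grow by a bounded factor. On the other hand, both conditions in the theorem
are stable under $C^0$-small changes of $g_0$. So it also holds for
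$C^0$-limits of Anosov metrics, which include all metrics of nonpositive
curvature.
\medskip

When both domains have Anosov dynamics they need not be Riemannian, or even
convex, and the conclusion is stronger. An \emph{Anosov domain} is a compact
domain $W\subset T^*M$, fiberwise star-shaped about the zero section with
smooth boundary transverse to the rays, such that the Reeb flow of
$\lambda|_{\p W}$ is Anosov. This is an open condition.

By an \emph{orbit equivalence} we mean a homeomorphism taking oriented orbits
to oriented orbits. A map $\phi$ between subsets of $T^*M$ is \emph{marked} if
$\pi\circ\phi$ is homotopic to the projection $\pi$. E.~Ghys \cite{Gh} showed
that an Anosov flow on a circle bundle over $M$ is orbit equivalent to a
fiberwise cover of a hyperbolic geodesic flow. For $\p W$ the Euler number
forces the cover to have degree one, and after changing the hyperbolic metric
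by a diffeomorphism the equivalence is marked. Hence the boundaries of any two
Anosov domains are related by a marked orbit equivalence. Also each class
$\gamma$ contains the projection of exactly one closed Reeb orbit on $\p W$.
Let $L_W(\gamma)$ be its period.

\begin{theorem}\label{domains}
Let $W_0,W_1$ be Anosov domains and suppose that
\[
0<A<\inf_\gamma\frac{L_{W_1}(\gamma)}{L_{W_0}(\gamma)}
\le\sup_\gamma\frac{L_{W_1}(\gamma)}{L_{W_0}(\gamma)}<B .
\]
Then there is a compactly supported Hamiltonian diffeomorphism $\Psi$ of
$T^*M$ with
\[
\Psi(AW_0)\subset W_1\subset\Psi(BW_0).
\]
Conversely, if $W_0$ has a marked exact symplectic embedding in $W_1$, then
$L_{W_0}\le L_{W_1}$.
\end{theorem}

The symplectic Banach--Mazur distance of Y.~Ostrover and L.~Polterovich, see
\cite{SZ}, is in its simplest marked form the infimum $d(W_0,W_1)$ of $\log C$
over those $C\ge1$ for which there are marked exact embeddings
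$C^{-1}W_0\to W_1\to CW_0$. Theorem \ref{domains} computes it.

\begin{corollary}\label{BM}
For Anosov domains,
$\displaystyle d(W_0,W_1)=\sup_\gamma\left|\log
\frac{L_{W_1}(\gamma)}{L_{W_0}(\gamma)}\right|$.
\end{corollary}

The two embeddings are $\Psi$ and $\Psi^{-1}$, so the value is unchanged if
their composition is required to be isotopic to the inclusion.

Theorem \ref{domains} comes from a statement about arbitrary $3$-manifolds.

\begin{theorem}\label{contact}
Let $\alpha_0,\alpha_1$ be contact forms with Anosov Reeb flows on closed
connected $3$-manifolds $Y_0,Y_1$, and let $h:Y_0\to Y_1$ be an orbit
equivalence. Suppose that the ratios
$\mathrm{period}(h(o))/\mathrm{period}(o)$, over all closed orbits $o$, lie in
a compact subset of $(A,B)$, where $A>0$. Then $h$ is homotopic to a
diffeomorphism $\phi$ with $\phi^*\alpha_1=f\alpha_0$ and $A<f<B$.
\end{theorem}

Without the bounds on $f$, such a contactomorphism is known from work of
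T.~Barthelm\'e, J.~Bowden and K.~Mann \cite{BM}.

Our method comes from D.~Burns and R.~Hind \cite{BH}. They proved that two
Anosov domains in the component of the hyperbolic ones are symplectomorphic
when their marked length spectra are equal. To do so they smooth the
homeomorphisms given by structural stability while nearly preserving the Reeb
direction. In this dimension that makes the straight path between the two
symplectic forms nondegenerate, and Moser's method applies.

When the spectra differ there is no smooth conjugacy to work towards, and we
must control the conformal factor produced by the path. This needs an estimate
on the smoothed map and on its inverse at the same time, which is Lemma
\ref{smooth}. (Related smoothings of foliated homeomorphisms appear in
\cite{BoM}.) For Theorem \ref{riem} there is not even an orbit equivalence.
Lemma \ref{forms} supplies a substitute for the weak stable foliation inside
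an arbitrary $D_g$.

\medskip\noindent{\bf Proof of the obstructions in Theorems \ref{riem} and
\ref{domains}}

For a fiberwise star-shaped domain $W$, consider symplectic homology with
$\mathbb Z/2$ coefficients in the class $\gamma$. The total group
$SH_\gamma(W)$ is the homology of a component of the free loop space
\cite{AS}, so it is nonzero. Let $c_W(\gamma)$ be the infimum of those $a$ for
which $SH_\gamma^{<a}(W)\to SH_\gamma(W)$ is nonzero.

This number is the period of a Reeb orbit in the class $\gamma$. It therefore
equals $L_W(\gamma)$ for an Anosov domain. For the codisk bundle of a Finsler
metric, reversible or not, the filtration is that of the loop space by length
\cite{GX}, so $c_W(\gamma)$ is the least length in $\gamma$.

A marked exact embedding of $W_0$ in the interior of $W_1$ induces transfer
maps $SH^{<a}_\gamma(W_1)\to SH_\gamma^{<a}(W_0)$, compatible with increasing
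$a$ \cite{Vi}. On the total groups this is the transfer map of a closed exact
Lagrangian in $T^*M$, which is an isomorphism \cite{AK}. Hence
\begin{equation}\label{mono}
c_{W_0}(\gamma)\le c_{W_1}(\gamma).
\end{equation}
Applied to $rW_0$ with $r\uparrow1$, this proves the converse in Theorem
\ref{domains}.

Now let $\iota$ be any symplectic embedding of $D_{g_0}$ in the interior of
$D_g$, hence in that of $rD_g$ for some $r<1$. The Lagrangian $\iota(M)$ has
the same nonzero self-intersection number as the zero section, so
$\pi\circ\iota|_M$ has degree $\pm1$. Such a map is onto on $\pi_1$, hence an
isomorphism there because surface groups are Hopfian. It is thus homotopic to
a diffeomorphism $f$. Replacing $g$ by $f^*g$, we may assume that $\iota$ is
marked.

For a suitable closed $1$-form $\sigma$, the translate $\iota-\sigma$ is an
exact embedding in $rD_g-\sigma$. A closed exact Lagrangian contains the
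differential of a Lipschitz function over almost every point \cite{AOS}.
Smoothing this function and using convexity of the fibers, we can change
$\sigma$ by an exact form so that the zero section is interior to
$rD_g-\sigma$. This domain is then the codisk bundle of the Finsler metric
$r|v|_g-\sigma(v)$, and \eqref{mono} gives
$L_{g_0}(\gamma)\le rL_g(\gamma)-\int_\gamma\sigma$. Adding the inequality for
$\gamma^{-1}$ gives $L_{g_0}\le rL_g$. \qed

\subsection{Relations with Teichm\"uller theory}

For two hyperbolic metrics, W.~Thurston \cite{Th} proved that the supremum of
the length ratios is the least Lipschitz constant of a homeomorphism isotopic
to the identity. The length ratios still define a distance in variable
curvature, studied in \cite{GKL}, but \cite{GMR} shows that inequalities
between lengths need not come from maps of the surface. Theorem \ref{riem}
says that Thurston's formula survives if maps of $M$ are replaced by
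symplectic maps of $T^*M$. On Teichm\"uller space, Corollary \ref{BM}
identifies $d$ with the larger of Thurston's two asymmetric distances.

\subsection{The remaining cases}

We do not decide whether the whole interior of $D_{g_0}$ embeds in $D_g$ when
the supremum in Theorem \ref{riem} equals one. We also prove nothing for
$\dim M\ge3$. There the analogue of Theorem \ref{riem} would imply the
conjectured volume inequality corresponding to \cite{CD}, and all three of our
lemmas use the dimension.

\section{Two technical lemmas}

The first lemma smooths an orbit equivalence.

\begin{lemma}\label{smooth}
Let $Y_i$, $\alpha_i$, $h$ be as in Theorem \ref{contact}, with Reeb fields
$R_i$. Suppose that $h$ is differentiable along orbits, with $dh(R_0)=aR_1$
for a continuous function $a>0$ on $Y_0$. Then $h$ is homotopic to smooth
diffeomorphisms $\psi$ for which $(\psi^*\alpha_1)(R_0)$ and
$\alpha_0(\psi^*R_1)$ are as uniformly close as we please to $a$ and $1/a$
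respectively.
\end{lemma}

\begin{proof}
The estimate on $\psi^{-1}$ rests on an observation in one variable.

\medskip\noindent{\bf Fact}
Let $\eta$ be continuous and strictly increasing on a compact interval, and
let $\epsilon>0$. For all small $c>0$ there is a smooth $\wt\eta$ with
$\wt\eta'\ge c$ and $|\wt\eta-\eta|\le2\epsilon c$.
\medskip

Indeed, for small $c$ we have $\eta(x)-\eta(t)\ge c(x-t)$ whenever
$x-t\ge\epsilon$. The nondecreasing function $\max_{t\le x}(\eta(t)-ct)$ then
differs from $\eta(x)-cx$ by at most $\epsilon c$. Mollify it and add $cx$.

The weak stable and weak unstable foliations of both flows are $C^1$
\cite{HK}, and $h$ preserves them. Take a finite cover of $Y_0$ by small boxes
$U_j$ and a subordinate partition of unity $\chi_j$. For $*=s,u$ choose $C^1$
submersions $x_j^*$ near $\overline U_j$ and $y_j^*$ near $h(\overline U_j)$
which define these foliations and satisfy
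\[
y_j^*\circ h=\eta_j^*\circ x_j^*,
\]
with $\eta_j^*$ continuous and strictly increasing. Choose smooth functions
$z_j$ near $h(\overline U_j)$ with $R_1z_j=1$. All implied constants below
depend only on these data.

The function $\zeta_0=\sum\chi_j\,(z_j\circ h)$ is continuous and has a
continuous derivative along $R_0$. Given a small $\delta>0$, mollify it in
flow boxes to get a smooth $\zeta$ with
$|\zeta-\zeta_0|+|R_0\zeta-R_0\zeta_0|<\delta$. Then choose $\epsilon$ with
\begin{equation}\label{order}
\epsilon\,(1+\|d\zeta\|_\infty)<\delta,
\end{equation}
and apply the Fact to all the $\eta_j^*$ with a common $c\le1$. For $p\in Y_0$
and $q$ near $h(p)$ put
\begin{align*}
F^*(p,q)&=\sum_j\chi_j(p)\big(y_j^*(q)-\wt\eta_j^*(x_j^*(p))\big),
\qquad *=s,u,\\
F^0(p,q)&=\sum_j\chi_j(p)z_j(q)-\zeta(p).
\end{align*}
Here we pick local coorientations near $p$, and replace
$(x_j^*,y_j^*,\wt\eta^*_j(t))$ by $(-x_j^*,-y_j^*,-\wt\eta^*_j(-t))$ where
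needed to make all the $dx_j^*$ positive. A different choice changes only the
sign of $F^*$.

As functions of $q$, the triple $(F^s,F^u,F^0)$ is a coordinate system on a
ball of fixed radius about $h(p)$. It has uniform bounds, since the
approximations enter only as additive constants. At $q=h(p)$ it is
$O(\delta)$. It therefore has a unique zero $q=\psi(p)$, at distance
$O(\delta)$ from $h(p)$, and $\psi$ is $C^1$.

The equation $F^*=0$ gives
$\sum\chi_j(p)\big(y_j^*(q)-y_j^*(h(p))\big)=O(\epsilon c)$. Because the
foliation is $C^1$, the differences $y_j^*(q)-y_j^*(h(p))$ with
$p\in\operatorname{supp}\chi_j$ have the same sign and bounded ratios. So each
of them is $O(\epsilon c)$, and so is each factor multiplying $d\chi_j$ in
$dF^*$.

Let $w=d\psi(v)$, and write $v=\alpha_0(v)R_0+v'$ and $w=\alpha_1(w)R_1+w'$.
Let $\nu_i^*$ be the unit conormals of the foliations. Differentiating the
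three equations gives
\begin{align}
n^*\nu_1^*(w')&=m^*\nu_0^*(v')+O(\epsilon c|v|),\label{trans}\\
\alpha_1(w)&=(a+O(\delta))\,\alpha_0(v)+O(|w'|)
+O\big((1+\|d\zeta\|_\infty)|v'|\big),\label{time}
\end{align}
where $n^*$ and $m^*/c$ are bounded below by a positive constant. In
\eqref{time} we used $R_0\zeta_0=a+\sum(R_0\chi_j)(z_j\circ h)$.

If $v=R_0$, then \eqref{trans} gives $w'=O(\epsilon)$, and so
$\alpha_1(w)=a+O(\delta)$.

If instead $w'=0$, we divide \eqref{trans} by $m^*$. The factor $c$ cancels,
so $v'=O(\epsilon|v|)$ and hence $v'=O(\epsilon|\alpha_0(v)|)$. Now
\eqref{order} and \eqref{time} give
\[
\alpha_1(w)=(a+O(\delta))\,\alpha_0(v).
\]
With $w=0$ this shows that $d\psi$ is injective. Thus $\psi$ is a covering
homotopic to a homeomorphism, and so a diffeomorphism. With $w=R_1$ it gives
$\alpha_0(\psi^*R_1)=1/a+O(\delta)$. Both estimates persist when $\psi$ is
replaced by a sufficiently $C^1$-close smooth map.
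\end{proof}

The second lemma concerns an arbitrary metric $g$. Let $\wt M$ be the
universal cover and $\p\wt M$ its circle at infinity. We need smooth
replacements for the differentials of Busemann functions, and we take them
from positive solutions of $\Delta K=\kappa^2K$. The nodal argument is of
Rad\'o--Kneser type, compare \cite{AN}. The cyclic order of differentials of
distance functions plays a similar part in \cite{Iv}.

\begin{lemma}\label{forms}
Let $0<r<1$. There are smooth closed $1$-forms $\theta_\xi$ on $\wt M$,
depending equivariantly and $C^\infty_{loc}$-continuously on
$\xi\in\p\wt M$, and a smooth function $k$ on $M$, with the following
properties.
\begin{itemize}
\item[(i)] $|\theta_\xi|_g<1$.
\item[(ii)] If $\xi$ is the attracting fixed point of a deck transformation
$\gamma\ne1$, then $\int_x^{\gamma x}\theta_\xi\ge rL_g(\gamma)$.
\item[(iii)] For each $x$, the map $\xi\mapsto\theta_\xi(x)$ parametrizes a
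convex Jordan curve in $T_x^*\wt M$, with $dk(x)$ strictly inside.
\end{itemize}
\end{lemma}

\begin{proof}
Let $G$ be the Green function of $\Delta_g-\kappa^2$ on $\wt M$. In terms of
the hyperbolic metric conformal to $g$, the equation
$\Delta_gK=\kappa^2K$ is a Schr\"odinger equation on the hyperbolic plane with
potential between two positive constants. We use two results of A.~Ancona
\cite{An} for such equations.

First, the Martin boundary is $\p\wt M$ and all its points are minimal. So
$G(\cdot,z)/G(o,z)$ converges as $z\to\xi$ to a positive solution $K_\xi$,
which depends continuously on $\xi$. Distinct $K_\xi$ are not proportional,
and a solution between $0$ and $K_\xi$ is a multiple of $K_\xi$.

Second, $G(x,z)\le CG(x,y)G(y,z)$ when $y$ lies on the hyperbolic segment
$[x,z]$ at distance at least one from its ends.

Fix $\epsilon>0$ with $(1-\epsilon)/(1+\epsilon)>r$. For large $\kappa$ put
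\[
\beta_\xi=\frac{\log K_\xi}{(1+\epsilon)\kappa},\qquad\theta_\xi=d\beta_\xi.
\]
This family is equivariant, and it is $C^\infty_{loc}$-continuous by elliptic
estimates.

\smallskip
(i) Suppose that this fails for a sequence $\kappa\to\infty$. Rescale lengths
by $\kappa$ about the offending points. By Harnack's inequality we obtain in
the limit a positive solution of $\Delta K=K$ on $\R^2$ with
$|dK|\ge(1+\epsilon)K$ at the origin. But every such solution is a positive
superposition of functions $e^{\langle x,e\rangle}$ with $|e|=1$ \cite{CL}, so
$|dK|\le K$.

\smallskip
(ii) Smoothing $d_g(\cdot,y)$ gives a function $\varrho$ within $1$ of it,
with $|d\varrho|\le1+\epsilon$ and with $|\Delta\varrho|$ bounded
independently of $y$. For large $\kappa$ the function
$e^{-(1-\epsilon)\kappa\varrho}$ is a supersolution. By the maximum principle
on an exhaustion, $G(x,y)\le Ce^{-(1-\epsilon)\kappa d_g(x,y)}$ away from the
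diagonal. Fix such a $\kappa$. Letting $z\to\xi$ in Ancona's inequality, we
find that
\begin{equation}\label{growth}
\beta_\xi(y)-\beta_\xi(x)\ge r\,d_g(x,y)-C
\end{equation}
whenever $y$ is on the hyperbolic ray from $x$ to $\xi$. Now take $x$ on the
hyperbolic axis of $\gamma$ and $y=\gamma^nx$, divide by $n$, and let
$n\to\infty$. This gives (ii), since on an orientable surface
$L_g(\gamma^n)=nL_g(\gamma)$ by the classical cut-and-paste argument
\cite{Mo}.

\smallskip
(iii) We show that $\theta_{\xi_1}(x),\theta_{\xi_2}(x),\theta_{\xi_3}(x)$ are
affinely independent for distinct $\xi_i$. The curve is then simple and meets
each line at most twice, so it is convex.

If they are dependent, some nontrivial combination $u=\sum c_iK_{\xi_i}$ has
$u(x)=0$ and $du(x)=0$. Changing its sign, we may assume that $c_2,c_3\le0$,
so that $u\le c_1K_{\xi_1}$. Minimality shows that $u\not\equiv0$. At $x$ it
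is asymptotic to a homogeneous harmonic polynomial of degree at least two
\cite{HW}. So there are four short rays from $x$ on which its signs alternate.

The two positive rays lie in different components $E_1,E_2$ of $\{u>0\}$.
Otherwise a Jordan curve in $\{u>0\}\cup\{x\}$ would enclose a negative ray,
contrary to the maximum principle. Thus $u_i=u\,1_{E_i}$ are nonzero
subsolutions with $u_1u_2=0$, dominated by a multiple of $K=K_{\xi_1}$.

For a nonnegative subsolution $w$ dominated in this way, put $s(w)=\sup w/K$.
The solutions with boundary values $w$ on an exhausting sequence of disks
increase to a solution between $w$ and $s(w)K$. By minimality this limit is
$s(w)K$. The construction is additive in $w$, so
\[
s(u_1)+s(u_2)=s(u_1+u_2)=\max\{s(u_1),s(u_2)\},
\]
which is a contradiction.

It remains to find $k$. Let $N(v)=\max_\xi\theta_\xi(v)$ be the support
function of our curves. It descends to a continuous function on $TM$. By
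\eqref{growth} there is a $D$ such that $\int N\ge1$ along every path in
$\wt M$ whose ends are at distance $D$.

The average of three distinct $\theta_\xi$ is exact, has norm less than one,
and lies strictly inside the curves. By cocompactness there is therefore a
$c>0$ such that $\int N\ge c\,\ell-2D$ along every path of length $\ell$
contained in a closed ball of radius $D$. A path with both properties has
$\int N\ge c_0\ell$, where $c_0=c/(1+2D)$.

Cut an arbitrary path each time it first reaches distance $D$ from the
previous cut. This gives $\int(N-c_0|\cdot|_g)\ge-2D$ for all paths. Let
$k_0(x)$ be the infimum of this integral over the paths in $M$ ending at $x$.
Then $k_0$ is Lipschitz and $dk_0\le N-c_0|\cdot|_g$ almost everywhere. A
sufficiently fine smoothing $k$ satisfies $dk(v)<N(v)$ for all $v\ne0$, as
required.
\end{proof}

\section{Proof of the main results}

Let $0<A<B$. We say that contact forms $\alpha,\alpha'$ on one $3$-manifold
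are \emph{$(A,B)$-related} if
\begin{equation}\label{related}
A\,\alpha(R)<\alpha'(R)<B\,\alpha(R)
\end{equation}
both when $R$ is the Reeb field of $\alpha$ and when it is that of $\alpha'$.
This forces $\alpha(R)$ and $\alpha'(R)$ to be positive. We first arrange this
relation, and then show that it suffices.

\subsection{Construction of related contact forms}

For an Anosov Reeb flow the measures on closed orbits are dense among the
invariant probability measures \cite{Si}. Suppose that the means of a
continuous function over closed orbits lie in a compact subset of an open
interval. It follows that for large $T$ so do its means over all orbit
segments of length $T$. We use this twice.

\medskip\noindent{\bf Two Anosov flows}

In the setting of Theorem \ref{contact}, denote the flows by $\varphi^i$ and
write $h(\varphi^0_tp)=\varphi^1_{\tau(p,t)}h(p)$, where $\tau$ is a
continuous cocycle increasing in $t$. Put
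\[
h_T(p)=\varphi^1_{b(p)}h(p),\qquad b(p)=\frac1T\int_0^T\tau(p,t)\,dt.
\]
This is an orbit equivalence homotopic to $h$. It is differentiable along
orbits with $a(p)=\tau(p,T)/T$.

Up to $O(1/T)$, the number $a(p)$ is the mean of $\tau(\cdot,1)$ over an orbit
segment of length $T$. The mean of $\tau(\cdot,1)$ over a closed orbit is the
ratio of periods. So $A<a<B$ for large $T$. Lemma \ref{smooth} now gives a
diffeomorphism $\psi$, homotopic to $h$, such that $\alpha_0$ and
$\psi^*\alpha_1$ are $(A,B)$-related.

\medskip\noindent{\bf An arbitrary metric}

In the setting of Theorem \ref{riem}, a cotangent lift identifies $D_{f^*g}$
with $D_g$. So we may assume that $\sup L_{g_0}/L_g<r<1$. Take $\theta_\xi$
and $k$ from Lemma \ref{forms}.

Let $Y=\p D_{g_0}$, with contact form $\alpha_0$, Reeb field $R_0$, flow
$\varphi_t$ and weak stable foliation $\F$. This foliation is transverse to
the fibers, and forward endpoints identify the lift of $Y$ over $\wt M$ with
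$\wt M\times\p\wt M$, the leaves being $\wt M\times\{\xi\}$ \cite{Kl}. The
bundle $T\F$ is $C^1$ \cite{HK}. Define
\[
P:Y\to T^*M,\qquad P(x,\xi)=\theta_\xi(x)-dk(x).
\]
Let $\theta$ be the continuous $1$-form on $Y$ given by
$\theta(v)=P(d\pi\,v)$. On each leaf it is smooth, closed and nowhere zero.

We shall find a smooth star-shaped domain $W$ in the interior of $D_g-dk$, and
marked diffeomorphisms $P':Y\to\p W$ and $H:Y\to Y$, such that $H^*\alpha_0$
and $P'^*\lambda$ are $(1,B)$-related for some $B$.

\smallskip\noindent\emph{Step 1: smoothing $P$.}
Let $\vartheta$ be the angle on the fibers of $Y$. Let $P_\delta$ be the
fiberwise convolution of $P$ with a smooth probability density $\rho$
supported in $[-\delta,\delta]$. By convexity its image lies in the interior
of $D_g-dk$.

On each fiber, $dP=\p_\vartheta P$ is a finite vector measure. Since the
curves are convex and enclose a fixed ball about the origin,
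$\det(P,dP)\ge c|dP|$ for one of the two orientations and some $c>0$. Put
$m=\rho*|dP|$, which is positive. As $P$ is uniformly continuous, for small
$\delta$ we have
\begin{equation}\label{star}
\det(P_\delta,\p_\vartheta P_\delta)\ge\tfrac c2\,m,
\qquad|\p_\vartheta P_\delta|\le m.
\end{equation}

In local coordinates $T\F$ is spanned by $C^1$ fields
$X_i=\p_{x_i}+A_i\p_\vartheta$, $i=1,2$. The derivatives $X_iP$ are
continuous, and $X_1P_2=X_2P_1$. Convolving the distributional identity
$\p_{x_i}P=X_iP-A_i\p_\vartheta P$ shows that $P_\delta$ is $C^1$ and that
\[
X_iP_\delta=\rho*X_iP+\int\rho(\vartheta-\vartheta')
\big(A_i(x,\vartheta)-A_i(x,\vartheta')\big)\,dP(\vartheta').
\]
By \eqref{star}, and because its fiber curves wind once about the origin,
$P_\delta$ is a $C^1$ diffeomorphism onto a star-shaped hypersurface. The form
$\omega=P_\delta^*d\lambda$ satisfies
\[
\omega(X_1,X_2)=O(\delta m),\qquad
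\omega(\p_\vartheta,X_i)=\p_\vartheta P_{\delta,i}.
\]

Write the pulled-back Reeb field as $R_\delta=v+t\p_\vartheta$ with
$v\in T\F$. Then $P_\delta(d\pi\,v)=1$ and
$\p_\vartheta P_\delta(d\pi\,v)=0$, so \eqref{star} bounds $|v|$ by a constant
$C_0$ independent of $\delta$. The equations $\omega(R_\delta,X_i)=0$ give
$t=O(\delta)$. Hence for small $\delta$ the field $R_\delta$ lies within
$O(\delta)$ of the fixed compact set
\[
Q=\{v\in T\F:\ \theta(v)\ge\tfrac12,\ |v|\le C_0\}.
\]

\smallskip\noindent\emph{Step 2: straightening $\theta$ along the leaves.}
In this step all derivatives are taken along $\F$. All objects are smooth on
the leaves, with leafwise derivatives continuous on $Y$.

By Lemma \ref{forms}(ii), the means of $\theta(R_0)$ over closed orbits are at
least $r\inf L_g/L_{g_0}>1$. For large $T$ put
\[
u=\frac1T\int_0^T(T-t)\,\theta(R_0)\circ\varphi_t\,dt,
\qquad\wt\theta=\theta+du.
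\]
Then $a=\wt\theta(R_0)$ is the mean of $\theta(R_0)$ over time $T$, so $a>1$.
The flow $\wt\varphi_t$ of $R_0/a$ preserves $\wt\theta$. We construct a
leafwise local diffeomorphism $H_0$ with $H_0^*\wt\theta=\theta$.

On a lifted leaf write $\theta=d\beta$ and $\wt\beta=\beta+u$. Let $c_s$ and
$\wt c_s$ be the unit speed flows along the level curves of $\beta$ and
$\wt\beta$, with larger values on the left. The flow $\wt\varphi$ identifies
the leaf with the product of $\R$ and any level set of $\wt\beta$, so each of
these level sets is a single line. The map $E(p)=\wt\varphi_{-u(p)}(p)$
satisfies $\wt\beta\circ E=\beta$. Hence
\[
E(c_sp)=\wt c_{\,y(p,s)}E(p)
\]
for a continuous cocycle $y$ over the flow $c_s$ on $Y$.

We claim that $y(p,s)\to+\infty$ as $s\to+\infty$. As $\beta$ has no critical
points, the orbit $\{c_sp\}$ is a properly embedded line in the lifted leaf.
It lies in the strip $|\wt\beta-\beta(p)|\le\sup|u|$, so
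$|y(p,s)|\to\infty$ at both ends. A gradient line of $\beta$ through $p$ meets
the orbit only once, and $\beta$ tends to $+\infty$ and $-\infty$ at its two
ends. Thus the half-plane above the strip lies to the left of the orbit and
the half-plane below lies to its right. So the orbit runs from one end of the
strip to the other in the direction of $\wt c$, which proves the claim.

By compactness, every $p$ has $y(p,s)>1$ for some $s$ in a fixed bounded
interval. The cocycle identity then gives an $S$ with $y(p,S)>0$ for all $p$.
Put
\[
H_0(p)=\wt c_{\,w(p)}E(p),\qquad w(p)=\frac1S\int_0^Sy(p,s)\,ds.
\]
Then $\wt\beta\circ H_0=\beta$, and the derivative of $H_0$ along the level
curve through $p$ is $y(p,S)/S>0$. So $H_0$ is as required.

The differential of $\wt\varphi_t$ preserves $R_0/a$ and $\ker\wt\theta$. It
contracts $\ker\wt\theta\cong T\F/\R R_0$ uniformly as $t\to+\infty$, because
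$\F$ is the weak stable foliation. Therefore $H=\wt\varphi_t\circ H_0$
satisfies $dH(v)=\theta(v)R_0/a+o(1)$ uniformly on $Q$. For large $t$ we
obtain
\begin{equation}\label{leaf}
0<\alpha_0(dH\,v)<\theta(v)\qquad
\text{if $v\in Q$, or if $v\in T\F$ and $dH\,v=R_0$.}
\end{equation}
In the second case this reads $0<1<a$, since $H^*\wt\theta=\theta$.

\smallskip\noindent\emph{Step 3: smoothing $H$.}
The metric $g_0$ has no conjugate points \cite{Kl}. Using its exponential map
we can therefore write the lift of $H$ as $(x,\xi)\mapsto(\exp_xZ,\xi)$, where
$Z$ is a section of $\pi^*TM$ over $Y$. Mollifying in foliation charts,
approximate $Z$, together with its leafwise derivative, by a $C^1$ section.

The new $H$ is $C^1$, fixes $\xi$, and is a local diffeomorphism on the
leaves. It is thus a local diffeomorphism of $Y$. Being homotopic to the
identity, it is a diffeomorphism. The strict inequalities \eqref{leaf}
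persist.

With $H$ now fixed, let $\delta\to0$. Then $P_\delta^*\lambda\to\theta$
uniformly and $R_\delta$ approaches $Q$. So for small $\delta$ we have
$0<H^*\alpha_0<P_\delta^*\lambda$ on both $R_\delta$ and $H^*R_0$. These are
open conditions on the $1$-jets of $H$ and $P_\delta$. We may therefore take
$H$ smooth, and replace $P_\delta$ by a smooth fiber-preserving map $P'$. Its
image bounds the required domain $W$.

\subsection{From related forms to Hamiltonian diffeomorphisms}

\begin{lemma}\label{gray}
If $\alpha,\alpha'$ are $(A,B)$-related contact forms on a closed connected
$3$-manifold, there is a diffeomorphism $\phi$, isotopic to the identity, with
$\phi^*\alpha'=f\alpha$ and $A<f<B$.
\end{lemma}

\begin{proof}
Let $R,R'$ be the Reeb fields. We have
\[
\alpha'\wedge d\alpha=\alpha'(R)\,\alpha\wedge d\alpha,\qquad
\alpha\wedge d\alpha'=\alpha(R')\,\alpha'\wedge d\alpha'.
\]
The left sides have equal integrals by Stokes' theorem, so the two forms
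define the same orientation. With respect to a positive volume form,
$d\alpha$ and $d\alpha'$ are therefore dual to positive multiples of $R$ and
$R'$.

It follows that $\alpha_t=(1-t)\alpha+t\alpha'$ is a contact form for
$0\le t\le1$, and that its Reeb field $R_t$ is a nonnegative combination of
$R$ and $R'$. By \eqref{related}, the function
$q=\alpha'(R_t)/\alpha(R_t)$ takes values in $(A,B)$.

Moser's proof of Gray's theorem gives an isotopy with
$\phi_t^*\alpha_t=f_t\alpha$ and $\p_t\log f_t=\dot\alpha_t(R_t)\circ\phi_t$.
Now
\[
\dot\alpha_t(R_t)=\frac{q-1}{1+t(q-1)}.
\]
This is increasing in $q$, and for constant $q$ its integral over $[0,1]$ is
$\log q$. Hence $\log A<\log f_1<\log B$.
\end{proof}

Applied to $\alpha_0$ and $\psi^*\alpha_1$, the lemma proves Theorem
\ref{contact}.

\begin{corollary}\label{extend}
Let $W_0,W_1\subset T^*M$ be smooth fiberwise star-shaped domains. Suppose
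that $\lambda|_{\p W_0}$ and $\psi^*\lambda$ are $(A,B)$-related for some
marked diffeomorphism $\psi:\p W_0\to\p W_1$. Then
$\Psi(AW_0)\subset W_1\subset\Psi(BW_0)$ for some compactly supported
Hamiltonian diffeomorphism $\Psi$.
\end{corollary}

\begin{proof}
Lemma \ref{gray} gives a marked diffeomorphism $\phi:\p W_0\to\p W_1$ with
$\phi^*\lambda=f\lambda$ and $A<f<B$. The map
\[
\Phi(sp)=\frac{s}{f(p)}\,\phi(p),\qquad p\in\p W_0,\quad s>0,
\]
preserves $\lambda$ on the complement of the zero section. It sends the graph
$\{s=f\}$, which lies between $A\,\p W_0$ and $B\,\p W_0$, onto $\p W_1$.

E.~Giroux and P.~Massot \cite{GM} proved that every coorientation-preserving
contactomorphism of the cosphere bundle of $M$ is contact isotopic to the lift
of a diffeomorphism of $M$. Since $\phi$ is marked, in our case that
diffeomorphism is isotopic to the identity. So $\Phi$ is the time-one map of a
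time-dependent Hamiltonian which is homogeneous of degree one.

Cut this Hamiltonian off near the zero section and near infinity, leaving it
unchanged near the compact set swept out by the shell $\{A\le s\le B\}$. The
resulting $\Psi$ agrees with $\Phi$ on the shell. It therefore maps the
compact domain bounded by $\{s=f\}$ onto $W_1$.
\end{proof}

For Theorem \ref{domains}, apply the first construction of Section 3.1 to a
marked orbit equivalence $\p W_0\to\p W_1$, and then use Corollary
\ref{extend}.

For Theorem \ref{riem}, apply Corollary \ref{extend} with $A=1$ to
$\psi=P'\circ H^{-1}$. This moves $D_{g_0}$ into $W$. Translation by $dk$ is a
Hamiltonian diffeomorphism, and it moves $W$ into the interior of $D_g$. \qed

\begin{thebibliography}{99}
\bibitem{AS} A. Abbondandolo and M. Schwarz, On the Floer homology of
cotangent bundles, \emph{Comm. Pure Appl. Math.} 59 (2006).
\bibitem{AK} M. Abouzaid and T. Kragh, On the immersion classes of nearby
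Lagrangians, \emph{J. Topol.} 9 (2016).
\bibitem{AN} G. Alessandrini and V. Nesi, Univalent $\sigma$-harmonic
mappings, \emph{Arch. Ration. Mech. Anal.} 158 (2001).
\bibitem{AOS} L. Amorim, Y.-G. Oh and J. Oliveira dos Santos, Exact Lagrangian
submanifolds, Lagrangian spectral invariants and Aubry--Mather theory,
\emph{Math. Proc. Cambridge Philos. Soc.} 165 (2018).
\bibitem{An} A. Ancona, Negatively curved manifolds, elliptic operators, and
the Martin boundary, \emph{Ann. of Math.} 125 (1987).
\bibitem{BM} T. Barthelm\'e and K. Mann, Orbit equivalences of $\R$-covered
Anosov flows and hyperbolic-like actions on the line (appendix with
J. Bowden), \emph{Geom. Topol.} 28 (2024).
\bibitem{BoM} J. Bowden and T. Massoni, preprint on the topological invariance
of Liouville structures (2025).
\bibitem{BH} D. Burns and R. Hind, Symplectic rigidity for Anosov
hypersurfaces, arXiv:math/0010288.
\bibitem{CL} L. Caffarelli and W. Littman, Representation formulas for
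solutions to $\Delta u-u=0$ in $\R^n$, \emph{MAA Stud. Math.} 23 (1982).
\bibitem{CS} M. Cossarini and S. Sabourau, Marked length spectrum and area of
surfaces with Anosov geodesic flow, arXiv:2610.32489.
\bibitem{CD} C. Croke and N. Dairbekov, Lengths and volumes in Riemannian
manifolds, \emph{Duke Math. J.} 125 (2004).
\bibitem{FZ} Q. Feng and J. Zhang, Notes on symplectic squeezing in
$T^*\mathbb T^n$ and spectra of Finsler dynamics, arXiv:2401.17635.
\bibitem{Gh} E. Ghys, Flots d'Anosov sur les 3-vari\'et\'es fibr\'ees en
cercles, \emph{Ergodic Theory Dynam. Systems} 4 (1984).
\bibitem{GM} E. Giroux and P. Massot, On the contact mapping class group of
Legendrian circle bundles, \emph{Compos. Math.} 153 (2017).
\bibitem{GMR} A. Gogolev and J. Marshall Reber, A counterexample to marked
length spectrum semi-rigidity, preprint (2023).
\bibitem{GX} W. Gong and J. Xue, Floer homology in the cotangent bundle of a
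closed Finsler manifold and noncontractible periodic orbits,
\emph{Nonlinearity} 33 (2020).
\bibitem{GKL} C. Guillarmou, G. Knieper and T. Lefeuvre, Geodesic stretch,
pressure metric and marked length spectrum rigidity, arXiv:1909.08666.
\bibitem{HW} P. Hartman and A. Wintner, On the local behavior of solutions of
non-parabolic partial differential equations, \emph{Amer. J. Math.} 75 (1953).
\bibitem{HK} S. Hurder and A. Katok, Differentiability, rigidity and
Godbillon--Vey classes for Anosov flows, \emph{Publ. Math. IH\'ES} 72 (1990).
\bibitem{Iv} S. Ivanov, Filling minimality of Finslerian 2-discs, \emph{Proc.
Steklov Inst. Math.} 273 (2011).
\bibitem{Kl} W. Klingenberg, Riemannian manifolds with geodesic flow of Anosov
type, \emph{Ann. of Math.} 99 (1974).
\bibitem{Mo} M. Morse, A fundamental class of geodesics on any closed surface
of genus greater than one, \emph{Trans. Amer. Math. Soc.} 26 (1924).
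\bibitem{Si} K. Sigmund, On the space of invariant measures for hyperbolic
flows, \emph{Amer. J. Math.} 94 (1972).
\bibitem{SZ} V. Stojisavljevi\'c and J. Zhang, Persistence modules, symplectic
Banach--Mazur distance and Riemannian metrics, arXiv:1810.11151.
\bibitem{Th} W. Thurston, Minimal stretch maps between hyperbolic surfaces,
arXiv:math/9801039.
\bibitem{Vi} C. Viterbo, Functors and computations in Floer homology with
applications I, \emph{Geom. Funct. Anal.} 9 (1999).
\end{thebibliography}
\end{document}
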